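# Negative Stiffness Exponent in Two Dimensional Spin Glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of the square-lattice Edwards–Anderson model with Gaussian bonds is studied analytically. We prove that, for some $\varepsilon>0$, the root-mean-square energy of a domain wall in a system of size $L$ is at most $CL^{-\varepsilon}$. The same bound holds for a droplet pinned at a free edge. The stiffness exponent is therefore strictly negative, and the wall has dimension at most $2-\varepsilon$. The proof maps ground-state energy differences exactly onto a loop-contraction process and bounds them by an effective resistance.

---

The droplet picture [1–3] assigns an energy of order $L^\theta$ to an excitation of size $L$. The sign of $\theta$ decides whether the order of the ground state is stiff at long distances. In two dimensions this sign has been known only from computation. Kawashima [4] produced droplets by reversing one spin against a frozen boundary. He found an energy exponent $-0.42(4)$, a volume dimension $1.80(2)$ and a surface dimension $1.10(2)$. Hartmann and Moore [5] attributed the difference between droplet and domain-wall exponents to corrections to scaling. The most precise estimates for walls are $\theta_S=-0.2793(3)$ and a dimension $1.27319(9)$ [6].

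Rigorous results lag far behind. To our knowledge, the best proved upper bound is the Fisher–Huse bound $\theta_S\le (d-1)/2=1/2$ [3,7], which allows the wall energy to diverge. Chatterjee [8] constructed macroscopic excitations whose energy *per boundary bond* vanishes. Newman and Stein [9] excluded critical droplet boundaries of positive density, without a rate. In this letter we prove that the total energy vanishes as a power of $L$.

We take
$$\mathcal H=-\sum_{(ij)}J_{ij}S_iS_j$$
with independent standard Gaussian $J_{ij}$, in two geometries.

The first is a cylinder of $L\times L$ plaquettes with free top and bottom, as in [6]. Let $E_W$ be the absolute difference between its periodic and antiperiodic ground-state energies. The wall consists of the bonds satisfied in exactly one of the two ground states.

The second is the box $|i|\le L$, $0\le j\le L$, with the spins at $|i|=L$ or $j=L$ frozen up. Let $E_D$ be the least excitation energy of a cluster that contains the spin $(0,0)$ and no frozen spin. This is the construction of [4], with the reversed spin on a free edge and a boundary condition independent of the bonds.

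We show that *there are constants $\varepsilon>0$ and $C$ such that, for all $L\ge4$ and every bond $e$ of the cylinder,*
$$\mathbb E E_W^2\le CL^{-2\varepsilon},\qquad \mathbb E E_D^2\le CL^{-2\varepsilon},\tag{1}$$
$$\mathbb P(e\in\text{wall})\le CL^{-\varepsilon}.\tag{2}$$
The proof has three parts. We identify the law of the energy with a quantity in a solvable merging process. We bound that quantity by the resistance of a lattice containing random short circuits. Finally, we show that this resistance decays.

First replace every bond by $n$ parallel bonds, where $n\ge3$ is odd. Give these independent random signs and independent exponential magnitudes $\ell_e$ of mean one. Their sum, divided by $\sqrt{2n}$, converges in law to a standard Gaussian. Since $E_W$ and $E_D$ are continuous and homogeneous in the couplings, it suffices to prove (1) for this model with $Cn$ in place of $C$. All constants below are independent of $n$.

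Let $G=(V,E)$ be the planar dual graph. It consists of plaquette centers, called *sites*, joined by *wires* of $n$ edges, together with two outer vertices $a,b$. For the cylinder, $a$ and $b$ are the two end faces. For the box, they are the parts of the outer face to the left and right of $(0,0)$.

Let $T$ be the set of vertices of $G$ incident to an odd number of negative bonds. It is a uniform even subset of $V$, independent of the $\ell_e$. The possible sets of unsatisfied bonds are exactly the edge sets whose odd-degree vertices form $T$, and the energy is a constant plus twice their length [10]. Passing to antiperiodic conditions, or from $S_{(0,0)}=1$ to $S_{(0,0)}=-1$, replaces $T$ by $T\triangle\{a,b\}$.

Put $U=T\triangle\{a\}$, a uniform odd set. Let $\phi(v)$ be the least length of an edge set whose odd-degree vertices form $U\triangle\{v\}$. In both geometries the energy in question is
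$$2\,|\phi(a)-\phi(b)|.\tag{3}$$

We compare $\phi$ with the following process, defined on any finite connected simple graph. Write $\delta B$ for the edges leaving a vertex set $B$. Independently for each nonempty $B\subsetneq V$, choose an outward *arrow* uniformly from $\delta B$, and an exponential *width* $y_B$ of rate $|\delta B|$. Start with the singletons. Whenever the arrows of some current sets form a cycle, replace these sets by their union.

Distinct cycles are disjoint, and merging one leaves the others intact, so the order of the mergers is irrelevant. The sets that appear are called *blocks*. Define the depth
$$d(v)=\sum_{\text{blocks }B\ne V,\ B\ni v}y_B .$$
This is the Chu–Liu–Edmonds algorithm [11] with exponential weights, studied by Ray and Sen [12]. We claim that
$$\big(\phi(u)-\phi(v)\big)_{u,v}\ \overset{\rm law}{=}\ \big(d(v)-d(u)\big)_{u,v}.\tag{4}$$

To prove (4), we describe $\phi$ by nested odd sets. These are the dual solutions of Edmonds and Johnson and the level sets of Sebő [13], but we verify directly everything we need. A *join hierarchy* on a set $B$ is defined recursively as one of the following:

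- a *star*: a center $v\in B$, a partition of $B\setminus\{v\}$ into $k\ge0$ sets carrying hierarchies, and one chosen edge from each set to $v$;
- an *odd cycle*: a partition of $B$ into an odd number $k\ge3$ of sets carrying hierarchies, and $k$ chosen edges joining them cyclically.

In a hierarchy on $V$, each vertex is a center exactly once. Put it in $U$ when its star has even $k$. By induction, every set of the hierarchy then contains an odd number of points of $U$.

Give these sets, except $V$, positive widths $y_B$. We say that $(U,\ell)$ *realizes* the hierarchy if $U$ is the set just defined and, for some such widths,
$$\ell_e\ge\sum_{B:\,e\in\delta B}y_B,$$
with equality exactly on the chosen edges. In that case
$$\phi(v)=\sum_{B\not\ni v}y_B.\tag{5}$$

Indeed, an edge set with odd vertices $U\triangle\{v\}$ must cross every $\delta B$ with $v\notin B$. This gives the lower bound in (5). To attain it, proceed downward from $V$. In a star, use all chosen edges except that of the child containing $v$, if there is one. In a cycle, match the children not containing $v$ in consecutive pairs. Repeat inside each child, with $v$ or the endpoint of the edge just used as its distinguished vertex. The result has the required parities. It crosses $\delta B$ once if $v\notin B$, and never if $v\in B$.

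A pair $(U,\ell)$ realizes at most one hierarchy. To see this, let $\eta(B)$ be the sum of the widths of the sets that do not contain $B$. By (5), $\phi(v)=\eta(B)$ for the star $B$ centered at $v$. For an edge $e=uv$,
$$\tfrac12\big(\phi(u)+\phi(v)+\ell_e\big)\ge\eta(B),$$
where $B$ is the smallest set containing both ends, and equality holds exactly when $e$ is chosen. Keep the vertices with $\phi\le\lambda$ and the edges for which the left side is at most $\lambda$. As $\lambda$ varies, the components are precisely the sets of the hierarchy. This recovers the sets, their widths and the chosen edges.

Now change variables from $\ell$ to the widths and the slacks of the unchosen edges. The Jacobian is block triangular, with a factor $1$ for each star and $2$ for each odd cycle. We absorb the latter by orienting the cycles. Moreover, $\sum_e\ell_e$ equals $\sum_By_B|\delta B|$ plus the total slack.

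Take small real numbers $q_v$, write $q(B)=\sum_{v\in B}q_v$, and suppose $q(V)=0$. The expectation of $e^{\sum q_v\phi(v)}$, restricted to the event that some hierarchy is realized, is then
$$Z_J(q)=2^{1-|V|}\sum_{\text{oriented join hierarchies}}\ \prod_{B\ne V}\frac1{|\delta B|+q(B)} .$$
For the arrow process, $Z_A(q)=\mathbb E e^{-\sum q_vd(v)}$ is the sum of the same product over all possible families of blocks with their arrows, without the prefactor. It is enough to show $Z_J=Z_A$. Setting $q=0$ then shows that a hierarchy is realized almost surely, and (4) follows from equality of Laplace transforms.

Treat the $q_v$ as independent indeterminates for the moment. Let $\alpha(B)$ be the sum of these products over arrow structures on $B$, including the factor for $B$ itself. Let $\beta(B)$ be the corresponding sum over oriented join hierarchies, multiplied by $2^{-|B|}$. With commuting variables satisfying $t_v^2=0$, put
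$$\Phi=\sum_B\alpha(B)\prod_{v\in B}t_v,\qquad \Psi=\sum_B\beta(B)\prod_{v\in B}t_v .$$
Write $\partial_v=t_v\,\partial/\partial t_v$ and
$$p_v=\partial_v\Psi,\qquad H_{uv}=\partial_u\partial_v\Phi,\qquad M_{uv}=\partial_u\partial_v\Psi .$$
Let $\mathsf A$ be the adjacency matrix and $c_v=\deg v+q_v$. Decomposing at the last merger gives
$$\sum_vc_v\partial_v\Phi=\sum_vt_v+\sum_{k\ge1}\frac{\operatorname{tr}(H\mathsf A)^k}{k},\tag{6}$$
$$\sum_vc_vp_v=\frac12\sum_vt_ve^{(\mathsf Ap)_v}+\sum_{k\ \rm odd}\frac{\operatorname{tr}(M\mathsf A)^k}{k}.\tag{7}$$
The terms $k=1$ subtract the internal edges of $B$ from its total degree, leaving $|\delta B|$. Each equation determines the coefficients recursively.

Equation (7) is solved by a Legendre transform of (6). Define $p$ by iteration from
$$p_v=\tfrac12(\partial_v\Phi)(\tilde t\,),\qquad \tilde t_v=t_ve^{(\mathsf Ap)_v},$$
and consider
$$\tfrac12\Phi(\tilde t\,)-\tfrac12\,p\cdot\mathsf Ap.\tag{8}$$
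Its first derivatives are the $p_v$. Its Hessian satisfies $M\mathsf A=X(1+M\mathsf A)$, where $X=\frac12H(\tilde t\,)\mathsf A$. Hence
$$1+M\mathsf A=(1-X)^{-1},\qquad 1-M\mathsf A=(1-X)^{-1}(1-2X).$$
The sum over odd $k$ in (7) therefore equals $-\frac12\log\det(1-2X)$, and (7) becomes one half of (6) evaluated at $\tilde t$. Thus (8) equals $\Psi$.

In particular, $2\beta(V)-\alpha(V)$ is a polynomial in the $\alpha(B)$ with $B\ne V$. Multiply by $q(V)$ and then set $q(V)=0$. This gives $Z_J=Z_A$ and proves (4).

The advantage of the arrow process is that it is local. Whether $B$ is a block depends only on the arrows of its proper subsets. Fix $\Omega\subsetneq V$. Declare some of its subsets forbidden, in such a way that singletons are allowed and supersets of forbidden sets are forbidden. Let $\mathcal B$ be the partition of $\Omega$ into maximal allowed blocks.

A given partition occurs exactly when all its members are blocks and every cycle of their arrows has a forbidden union. These two conditions involve independent arrows. Consequently:

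(∗) *Given $\mathcal B$, its arrows are uniform among the choices in which every cycle has a forbidden union.*

Apply (∗) to $\Omega=V\setminus\{a,b\}$ with nothing forbidden. The arrows form a uniform spanning forest of the contracted graph $G/\mathcal B$, rooted at $a$ and $b$. Let $R$ be the effective resistance between $a$ and $b$ in $G/\mathcal B$, with unit resistance on each edge.

Consider the successive blocks $B_j$ that contain $a$ but not $b$, starting from $B_0=\{a\}$. Follow the arrow of $B_j$ and then the forest. If this path returns to $B_j$, it is absorbed to form $B_{j+1}$. If it reaches $b$, the sequence ends.

Given the history, the unexplored arrows form a uniform forest rooted at $B_j$ and $b$. By Wilson's theorem [14], its paths are loop-erased random walks. The probability of ending is therefore the conductance between $B_j$ and $b$, divided by $|\delta B_j|$. That conductance is at least $1/R$, since $a\in B_j$.

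Regard $y_{B_j}$ as the holding time in state $B_j$. The process is then stopped at rate at least $1/R$. Given $\mathcal B$, its lifetime $\tau_a=\sum_jy_{B_j}$ is dominated by an exponential variable of mean $R$. The same holds for $\tau_b$. Since $d(a)-d(b)=\tau_a-\tau_b$, (4) yields
$$\mathbb E\big(\phi(a)-\phi(b)\big)^2\le4\,\mathbb ER^2.\tag{9}$$
A related comparison with resistances, on trees, appears in [12].

It remains to show that the short circuits supplied by the blocks make $R$ small. We use a subadditive quantity and a multiscale Poincaré inequality of the kind developed in quantitative homogenization [15].

Place the sites at $(\mathbb Z+\frac12)^2$. A *box* is a square with integer corners and side a power of two. Its sides cut wires at their midpoints. A continuous, piecewise smooth function on the wires of a box $Q$ is *admissible* if it is constant on each block contained in $Q$, including the internal edges of that block.

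Let $\mathcal E_Q(f)$ be the Dirichlet energy, each edge having resistance one. Let $|Q|$ be the area. Define the mean gradient $z_Q(f)\in\mathbb R^2$ by summing the increments of $f$ along the horizontal and along the vertical wires, and dividing by $|Q|$. Define a positive definite matrix $R_Q$ by
$$\xi\cdot R_Q\xi=\max_{f\ \rm admissible}\Big(2\xi\cdot z_Q(f)-\frac{\mathcal E_Q(f)}{|Q|}\Big).\tag{10}$$
Every admissible $f$ then satisfies
$$z_Q\cdot R_Q^{-1}z_Q\le\mathcal E_Q/|Q|,\qquad |z_Q|^2\le|R_Q|\,\mathcal E_Q/|Q|,\tag{11}$$
where $|R_Q|$ is the Frobenius norm.

Set $m_k=\mathbb E|R_Q|^2$ for a box of side $2^k$. Restricting functions in (10) shows that $R_Q$ is at most the average of the matrices of its four quarters. These are independent, and their mean is a scalar matrix by rotational symmetry. Hence
$$m_{k+1}\le m_k-\tfrac34\,\mathbb E|R_Q-\mathbb ER_Q|^2.\tag{12}$$

To bound $m_0$, consider the $\nu=(n-1)/2$ interior vertices of a half-wire. Suppose that they split into $k$ maximal blocks, so that the half-wire has resistance $r\le k+1$. Let $w(t)=\sum_lw_lt^l$, where $2w_l$ is the probability that an interval of $l$ vertices is a block.

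There are $k+1$ acyclic choices of arrows, so the probability of $k$ blocks is the coefficient of $t^\nu$ in $(k+1)w^k$. Normalization forces $(1-w)^{-2}=(1-t)^{-1}$. Therefore
$$\sum_k(k+1)(k+2)(k+3)w^k=6(1-t)^{-2},$$
and $\mathbb Er^2\le6(\nu+1)$. For a unit box, $R_Q$ is diagonal and its trace is the total resistance of the four contracted arms. Thus
$$\mathbb Er^2\le Cn,\qquad m_0\le Cn.\tag{13}$$

We next show how the matrices $R_Q$ control functions. Let $P$ be a box of side $s=2^\kappa$. Its sub-boxes of side $2^{-i}s$ form *generation $i$*. For a function $u$ on the wires, let $\zeta_i(u)$ be the $L^{4/3}$ mean of $|z(u)|$ over that generation. For $i=\kappa$, use the total variation of $u$ in each unit box in place of $|z|$. Let $u_j$ be obtained by averaging $u$ over the sites of each box of generation $j$. All norms are normalized averages over sites.

The difference between the averages of $u$ on two adjacent boxes of side $\sigma$ is $\sigma^{-2}\int\psi\,du$, integrated along the wires in the direction joining them. Here $\psi$ counts the pairs of corresponding sites between which the point lies. It lies in $[0,\sigma]$ and varies by at most $\sigma'$ on a box of side $\sigma'$. Expand $\psi$ as the telescoping sum of its averages over successive generations, and bound the last remainder by total variation. Minkowski's inequality gives
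$$\|u_j-u_{j-1}\|_{4/3}\le Cs\sum_{i\ge j}2^{-i}\zeta_i(u).\tag{14}$$

Define
$$W_P^2=\sum_{i=0}^{\kappa}2^{-i/2}\,\big(\text{mean of }|R_{P'}|^2\text{ over generation }i\big).$$
For admissible $f$, (11) and Hölder's inequality give
$$\zeta_i(f)\le C\,2^{i/8}\,\big(W_P\mathcal E_P(f)\big)^{1/2}/s.\tag{15}$$
This includes $i=\kappa$, because the total variation in a unit box is at most $(\mathcal E\operatorname{tr}R)^{1/2}$.

Since $f_j-f_{j-1}$ is constant on $4^j$ equal boxes, its $L^2$ norm is at most $2^{j/2}$ times its $L^{4/3}$ norm. Combining (14) and (15),
$$\|f-f_j\|_2^2\le C\,2^{-3j/4}\,W_P\mathcal E_P(f).\tag{16}$$
The same expansion of $\psi$ shows that the averages $\bar f_P,\bar f_{P'}$ over adjacent boxes of equal size obey
$$|\bar f_P-\bar f_{P'}|^2\le C\,(W_P+W_{P'})\,\mathcal E_{P\cup P'}(f).\tag{17}$$
It also bounds by $CW_P\mathcal E_P(f)$ the squared difference between $\bar f_P$ and the average of $f$ over the wire ends on one side of $P$.

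The central estimate is that, for some $0<\varepsilon<1/4$,
$$m_k\le Cn\,4^{-\varepsilon k}.\tag{18}$$
It suffices to find $\varepsilon$ and $k_0$ such that, for every $n$ and every $k\ge k_0$, the following fails:
$$m_j\le4^{\varepsilon(k-j)}m_k\quad\text{for all }j\le k.\tag{19}$$
For then $4^{\varepsilon k}m_k$ sets no new record from $k_0$ on, and (18) follows from (12) and (13).

Suppose instead that (19) holds along a sequence with $\varepsilon\to0$ and $k\to\infty$, in which $n$ may vary. We will show that the network then has almost linear coordinates, which rules out large blocks. We will also show that such coordinates force a large block to form with positive probability.

Put $\rho=(m_k/2)^{1/2}$, and let $Q$ be a box of side $N=2^{k-1}$ centered at the origin. By (12) and (19), every $P$ in a fixed generation of $Q$ satisfies
$$R_P/\rho\to I\ \text{ in }L^2,\qquad\limsup\,\mathbb EW_P^2/\rho^2\le C,\tag{20}$$
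where $C$ does not depend on the generation. Below, all limits are in probability along this sequence.

Let $f$ maximize (10) in $Q$ for a coordinate unit vector $\xi$. Average over a fixed generation the quantity
$$(z_P-R_P\xi)\cdot R_P^{-1}(z_P-R_P\xi)+\Big(\frac{\mathcal E_P}{|P|}-z_P\cdot R_P^{-1}z_P\Big).$$
The result is the average of $\xi\cdot R_P\xi$ minus $\xi\cdot R_Q\xi$, which is $o(\rho)$. Both terms are nonnegative by (11), so
$$z_P(f)/\rho\to\xi,\qquad \mathcal E_P(f)/(\rho|P|)\to1.\tag{21}$$

Let $u=f/\rho-\xi\cdot x$, shifted to have mean zero. For fixed $i$, (21) gives $\zeta_i(u)\to0$. By (15) and (20), $\sup_i2^{-i/8}\zeta_i(u)$ is bounded in probability. Hence (14) implies
$$\sum_{j\ge1}2^{3j/4}\|u_j-u_{j-1}\|_{4/3}\le CN\sum_i2^{-i/4}\zeta_i(u)=o(N).$$
A row meets $2^j$ boxes of generation $j$. The left side therefore bounds the $L^{4/3}$ mean, over rows, of the maximum of $|u|$ on the sites of a row. The same is true for columns.

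Thus every point with $|x|_\infty\le N/3$ lies in a rectangle of diameter $o(N)$ whose perimeter sites have $|u|=o(N)$. The maximizer $f$ is harmonic on the contracted network. A block that meets both the rectangle and its exterior contains a perimeter site. The maximum principle therefore gives $|u|=o(N)$ throughout the rectangle.

Taking both choices of $\xi$, we obtain a map $F=(f^{(1)},f^{(2)})/\rho$ that is constant on every block in $Q$ and satisfies
$$\sup_{|x|_\infty\le N/3}|F(x)-x|=o(N).\tag{22}$$

Fix an integer $g\ge10$, to be chosen below, and put $s=2^{-g}N$. Let $\Omega$ be the set of vertices with $2^{-g}s<|x|_\infty<N/4$. Forbid a subset if its induced subgraph contains a cycle around the origin. Such a set has diameter at least $4^{-g}N$. By (22),
$$\mathbb P(\text{no block in }\Omega\text{ is forbidden})\to1.\tag{23}$$

Let $\mathcal B$ be the partition of $\Omega$ into maximal allowed blocks, and let $\Delta_0$ be the Dirichlet Laplacian of $\Omega/\mathcal B$. Let $\Delta_1$ be the same operator with a phase $\sqrt{-1}$ on the edges crossing the positive horizontal axis upward, and the conjugate phase downward. It is well defined, because the phases can be gauged away inside each allowed block.

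Forman's theorem [16] states that the determinant of such a Laplacian is the sum, over all choices of one arrow per contracted vertex, of $\prod_{\rm cycles}(1-\text{holonomy})$. Thus $\det\Delta_0$ counts the acyclic choices. In $\det\Delta_1$, a cycle that does not surround the origin has weight zero. The two orientations of a surrounding cycle have total weight $(1-\sqrt{-1})+(1+\sqrt{-1})=2$. So $\det\Delta_1$ counts the choices in which every cycle surrounds the origin. All these choices are permitted in (∗), whence
$$\mathbb P(\text{no block in }\Omega\text{ is forbidden}\mid\mathcal B)\le\frac{\det\Delta_0}{\det\Delta_1}.\tag{24}$$

To estimate this ratio, consider the ring of twelve boxes of side $s$ that tile $s\le|x|_\infty\le2s$. Give each site of the ring the mass $1/(\rho s^2)$. Let $\mu$ be the diagonal matrix of the masses of the blocks, and put
$$K_l=\mu^{1/2}\Delta_l^{-1}\mu^{1/2},\qquad l=0,1.$$

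The largest eigenvalue $\lambda$ of $K_0$ is large. Let $\chi$ equal one for $s/2\le|x|_\infty\le4s$, and zero for $|x|_\infty\le2^{1-g}s$ and for $|x|_\infty\ge N/8$. In between, let it be linear in $\log|x|_\infty$, so that $|\nabla\chi|\le C/(g|x|)$.

By (22), with probability tending to one, $h=\chi\circ F$ equals one on the ring and vanishes near the boundary of $\Omega$. It is constant on blocks. The chain rule and (21), applied in generation $2g+3$, bound its energy by $C/(g\rho)$. Since $\langle h,\mu h\rangle=12/\rho$,
$$\lambda\ge cg\tag{25}$$
with probability tending to one, where $c>0$ does not depend on $g$.

In contrast, $K_1$ is bounded independently of $g$. Let $W$ be the largest $W_P$ in the ring, and let $h$ be a vector on which $\Delta_1$ acts. Its real and imaginary parts are admissible on each ring box, since a block inside such a box is allowed. Apply (17) to successive boxes, changing gauge across the axis. One turn multiplies the average by $\sqrt{-1}$, so every box average satisfies $|\bar h_P|^2\le CW\langle h,\Delta_1h\rangle$. Together with (16), this gives
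$$\langle h,\mu h\rangle\le C\,(W/\rho)\,\langle h,\Delta_1h\rangle .$$
If the $12\cdot4^j$ averages of generation $j$ vanish, (16) supplies an extra factor $2^{-3j/4}$. The min–max principle then yields
$$\operatorname{tr}K_1^3\le C(W/\rho)^3\Big(1+\sum_j4^j2^{-9j/4}\Big)\le C'(W/\rho)^3.\tag{26}$$

Put $Y_l=K_l(1+K_l)^{-1}=\mu^{1/2}(\Delta_l+\mu)^{-1}\mu^{1/2}$. Then
$$\log\frac{\det\Delta_1}{\det\Delta_0}=\log\frac{\det(\Delta_1+\mu)}{\det(\Delta_0+\mu)}+\sum_{j\ge1}\frac{\operatorname{tr}Y_0^j-\operatorname{tr}Y_1^j}{j}.$$
In the random-walk expansion, $\Delta_1$ differs from $\Delta_0$ only by a phase attached to each path. Hence the first term on the right and every summand are nonnegative. Keep only $j\ge3$. For $x\ge0$,
$$\log(1+x)-\frac32\le\sum_{j\ge3}\frac1j\Big(\frac{x}{1+x}\Big)^j\le x^3 .$$
With (25) and (26), we obtain
$$\log\frac{\det\Delta_1}{\det\Delta_0}\ge\log(1+cg)-\frac32-C'(W/\rho)^3 .$$

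By (20), there is a $C_0$, independent of $g$, such that $W\le C_0\rho$ with limiting probability at least $0.9$. Choose $g$ so large that the right side exceeds $\log2$ on this event. Then (24) bounds the upper limit of the probability in (23) by $0.9\times\frac12+0.1<1$. This contradiction proves (18).

We can now return to the spin glass. Recall that $1/R$ is the least energy $\mathcal E$ of a function that is constant on the blocks in $V\setminus\{a,b\}$ and has $f(a)=0$, $f(b)=1$.

Tile the cylinder by boxes of side at most $L/2$, using at most $CL/2^j$ boxes of side $2^j$. The increments of $f$ along the $L$ vertical lines from $a$ to $b$ add up to $L$. By (11) and the Cauchy–Schwarz inequality,
$$R\le L^{-2}\Big(\sum_Q|Q|\,|R_Q|+\sum r\Big),$$
where the last sum runs over the $2L$ half-wires attached to $a$ and $b$. Minkowski's inequality, (13) and (18) give $\mathbb ER^2\le CnL^{-2\varepsilon}$.

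For the droplet, take two boxes $P,P'$ of side $s\in(L/4,L/2]$ resting on the free edge and meeting at $(0,0)$. Compare successively $f(a)$, the average on the bottom of $P$, $\bar f_P$, $\bar f_{P'}$, the average on the bottom of $P'$, and $f(b)$. By (17) and the sentence following it,
$$R\le C\Big(W_P+W_{P'}+s^{-2}\sum r\Big),$$
where the sum runs over the $2s$ half-wires below the two boxes. Since $\varepsilon<1/4$, (18) gives $\mathbb EW_P^2\le Cns^{-2\varepsilon}$, and again $\mathbb ER^2\le CnL^{-2\varepsilon}$. Inserting these bounds in (3) and (9), and letting $n\to\infty$, proves (1).

For (2), fix all Gaussian couplings except $J_e$. Each of the two ground-state energies is piecewise linear in $J_e$, with slope changing once, from $1$ to $-1$. Their signed difference $\delta E$ has constant slope $\pm2$ between the two thresholds and slope zero elsewhere. Almost surely, $e$ belongs to the wall exactly when $J_e$ lies between the thresholds. Gaussian integration by parts gives
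$$2\,\mathbb P(e\in\text{wall})\le\mathbb E|J_e\,\delta E|\le(\mathbb EE_W^2)^{1/2},$$
which is (2). The mean length of the wall is therefore at most $CL^{2-\varepsilon}$.

The droplets in (1) are also large. The least cost of reversing the product of the spins on a given bond is $2|J_e-J_c|$, where $J_c$ does not depend on $J_e$. This cost is below $\delta$ with probability at most $\delta$. A droplet that misses the spin $(l,0)$ reverses one of $l$ bonds along the free edge, so
$$\mathbb P\big(E_D\le\delta,\ (l,0)\notin\text{droplet}\big)\le l\delta .$$
Take $\delta=L^{-\varepsilon/2}$ and $l=\lceil L^{\varepsilon/4}\rceil$. By (1), the droplet spans at least $L^{\varepsilon/4}$ with probability tending to one. Taking $l=L$ instead gives $\mathbb EE_D\ge c/L$.

In summary, we have proved that the stiffness exponent of the two-dimensional Gaussian spin glass is strictly negative, in place of the earlier bound $\theta_S\le1/2$. Droplets pinned at a free edge grow without bound while their energy decays as a power, and domain walls have dimension strictly below two. The value of $\varepsilon$ is not explicit, because (18) was obtained by contradiction. The mapping needs the reversed spin and the frozen boundary to share a face, so it does not cover the central-spin droplet of [4]. The volume dimension of droplets, and the equality of the droplet and stiffness exponents, remain unproved.

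---

[1] W. L. McMillan, Phys. Rev. B **30**, 476 (1984).

[2] A. J. Bray and M. A. Moore, J. Phys. C **17**, L463 (1984).

[3] D. S. Fisher and D. A. Huse, Phys. Rev. B **38**, 386 (1988).

[4] N. Kawashima, *Fractal droplets in two dimensional spin glasses*, cond-mat/9910366.

[5] A. K. Hartmann and M. A. Moore, Phys. Rev. Lett. **90**, 127201 (2003).

[6] H. Khoshbakht and M. Weigel, Phys. Rev. B **97**, 064410 (2018).

[7] For the proof and its history, see L.-P. Arguin, C. M. Newman, D. L. Stein and J. Wehr, arXiv:1403.1208, and N. Read, arXiv:1709.05270.

[8] S. Chatterjee, arXiv:2301.04112.

[9] C. M. Newman and D. L. Stein, arXiv:2510.27507 and arXiv:2611.31584.

[10] I. Bieche, R. Maynard, R. Rammal and J. P. Uhry, J. Phys. A **13**, 2553 (1980); F. Barahona, J. Phys. A **15**, 3241 (1982).

[11] Y. J. Chu and T. H. Liu, Sci. Sinica **14**, 1396 (1965); J. Edmonds, J. Res. Natl. Bur. Stand. B **71**, 233 (1967).

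[12] G. Ray and A. Sen, *Minimal spanning arborescence*, arXiv:2401.13238.

[13] J. Edmonds and E. L. Johnson, Math. Programming **5**, 88 (1973); A. Sebő, J. Combin. Theory B **49**, 10 (1990).

[14] D. B. Wilson, Proc. 28th ACM Symposium on Theory of Computing, 296 (1996).

[15] S. Armstrong, T. Kuusi and J.-C. Mourrat, *Quantitative Stochastic Homogenization and Large-Scale Regularity* (Springer, 2019); S. Armstrong and T. Kuusi, *Renormalization group and elliptic homogenization in high contrast*, arXiv:2405.10732.

[16] R. Forman, Topology **32**, 35 (1993); R. Kenyon, Ann. Probab. **39**, 1983 (2011).
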